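\documentclass[11pt,oneside,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}

\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Spr}{\mathcal{S}^{\mathrm{pr}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}[1]{\langle #1\rangle}
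\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Cum}{Cum}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Limit laws in multiplicative approximation]{Poisson, Gaussian and Stable Laws in Multiplicative Diophantine Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 11K60, Secondary: 37A44, 60F05}
\keywords{Multiplicative Diophantine approximation, lattice point counting, stable laws}

\begin{abstract}
We count the integers $q<T$ with $q\|qx_1\|\cdots\|qx_d\|<b$ for a random point $x$ in dimension $d\ge2$. We show that the central limit theorem holds if and only if $b(\ln T)^d\to\infty$ and $b(\ln T)^{-d}\to0$. The limit is compound Poisson at the lower threshold, and it is an infinitely divisible law given by a Voronoi series at the upper threshold. Beyond that, as long as $T/b\to\infty$, it is stable of index $2(d+1)/(d+2)$.
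\end{abstract}

\maketitle

\section{Introduction}

Fix $d\ge2$ and put $n:=d+1$. Given $x\in\bT^d=(\bR/\bZ)^d$, we ask how often the product
\[
q\,\|qx_1\|\cdots\|qx_d\|,\qquad q\in\bN,
\]
falls below a level $b>0$. Here $\|\cdot\|$ is the distance to $\bZ$. Thus we study
\[
N_{b,T}(x):=\big|\{q\in\bN:\ q\,\|qx_1\|\cdots\|qx_d\|<b,\ q<T\}\big|,
\]
where $x$ is uniformly distributed, $T\to\infty$, and $b$ is an arbitrary function of $T$. For almost every $x$, this is the number of points $(qx+p,q)$ with $(p,q)\in\bZ^{d}\times\bZ$ in
\[
\Omega_{b,T}:=\big\{(u,y)\in\bR^d\times\bR:\ |u_1\cdots u_d|\,y<b,\ |u_i|\le\tfrac12,\ 1\le y<T\big\}.
\]

Asymptotic formulas for counting functions of this kind can be found in \cite{WY,Wid,BFG1}. For $d=2$, Bj\"orklund, Fregoli and Gorodnik \cite{BFG} proved that $N_{b,T}$ satisfies a central limit theorem when $(\ln T)^{-6/5+\eps}\le b<1$. Our first result determines the exact range of this theorem in every dimension $d\ge 2$.

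\begin{theorem}\label{th:1}
The functions
\[
\frac{N_{b,T}(x)-\Vol(\Omega_{b,T})}{\Vol(\Omega_{b,T})^{1/2}},\qquad x\in\bT^d,
\]
converge in distribution to a non-degenerate normal law if and only if
\begin{equation}\label{eq:range}
b\,(\ln T)^{d}\to\infty\qquad\text{and}\qquad b\,(\ln T)^{-d}\to0 .
\end{equation}
In this case the limit has mean zero and variance $\sigma^2:=2\zeta(d)/\zeta(d+1)-1$.
\end{theorem}

For $d=2$, the series printed for the variance in \cite[Theorem~1.1]{BFG} sums to $4\zeta(3)\sigma^2$. It should be multiplied by $\zeta(3)^{-1}$, as in \cite[Proposition~8.3]{BFG}, and by $1/4$, which is the limit of $b|\mathcal F_\Omega|/V_\Omega$ in the notation of that paper.

We also find the limit laws outside the range \eqref{eq:range}. Put
\[
L:=\ln(T/b),\qquad M:=\frac{(2L)^d}{d!},\qquad \alpha:=\frac{2n}{n+1},\qquad \cE(s):=e^{is}-1-is .
\]
Away from the coordinate hyperplanes, the Fourier transform of the indicator function of $\{v\in\bR^n:|v_1\cdots v_n|<1\}$ is a continuous function $\cJ(|\xi_1\cdots\xi_n|)$; see Lemma~\ref{l:kernel}. We define
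\[
\cV(z):=\sum_{j\ge1}\cJ(j^nz),\qquad
\Xi(\vartheta):=\frac1{\pi\sqrt n}\sum_{j\ge1}\frac{\cos\big(2\pi j\vartheta+(n-3)\pi/4\big)}{j^{(n+1)/2}} .
\]

\begin{theorem}\label{th:2}
Assume that $T/b\to\infty$, and write $N=N_{b,T}$ and $V=\Vol(\Omega_{b,T})$.
\begin{enumerate}
\item[(i)] If $bM\to\lambda\in(0,\infty)$, then $N$ converges in distribution to $Y_1+\dots+Y_P$. Here $P,Y_1,Y_2,\dots$ are independent, $P$ is Poisson with mean $\lambda/\zeta(n)$, and the $Y_i$ are positive integers with $\mathbb P(Y_i\ge j)=j^{-n}$.
\item[(ii)] If $b/M\to\lambda\in(0,\infty)$, then $(N-V)/b$ converges in distribution to the law with characteristic function
\[
\exp\Big(\frac1{\lambda\,\zeta(n)}\int_0^\infty\cE\big(t\,\cV(z)\big)\,dz\Big).
\]
\item[(iii)] If $b/M\to\infty$, then $(N-V)/(b^{1-1/\alpha}M^{1/\alpha})$ converges in distribution to the $\alpha$-stable law with characteristic function
\[
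\exp\Big(\frac1{\zeta(n)}\int_0^\infty\!\!\int_0^1\cE\big(t\,z^{-1/\alpha}\,\Xi(\vartheta)\big)\,d\vartheta\,dz\Big).
\]
\end{enumerate}
\end{theorem}

For $d=2$, the fluctuations in (iii) have size $b^{1/3}L^{4/3}$ and a $3/2$-stable limit. Part (i) implies that $\frac{(2\ln T)^d}{d!}\min_{q<T}q\|qx_1\|\cdots\|qx_d\|$ is asymptotically exponential with mean $\zeta(n)$. When $T/b$ stays bounded we do not identify a limit law, and only show that $(N-V)/V^{1/2}\to0$ in measure.

We next allow a lower bound on the product. Fix $c\in(0,1)$, and for $0\le a<b$ let $N_{a,b,T}(x)$ be the number of points $(qx+p,q)$ in
\[
\Omega_{a,b,T}:=\big\{(u,y):\ a<|u_1\cdots u_d|\,y<b,\ |u_i|\le c,\ 1\le y<T\big\}.
\]
For $0\le\theta<1$, put
\[
G_\theta(z):=\big|\{j\in\bN:\ \theta<j^nz<1\}\big|,\qquad
\sigma(\theta)^2:=\frac1{(1-\theta)\zeta(n)}\int_0^1G_\theta(z)^2\,dz .
\]
Then $1\le\sigma(\theta)\le\zeta(n/2)$, and $\sigma(0)^2=\zeta(n)^{-1}\sum_{j,j'}\max(j,j')^{-n}=\sigma^2$.

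\begin{theorem}\label{th:3}
Theorems \ref{th:1} and \ref{th:2} hold for $N_{0,b,T}$ with every $c\in(0,1)$. Moreover, let $b$ be bounded, let $0\le a<b$ be arbitrary, and write $N=N_{a,b,T}$, $V=\Vol(\Omega_{a,b,T})$ and $\theta=a/b$.
\begin{enumerate}
\item[(i)] The functions $(N-V)/(\sigma(\theta)V^{1/2})$ converge in distribution to the standard normal law if and only if $V\to\infty$.
\item[(ii)] If $V\to\lambda\in(0,\infty)$, then for every $t\in\bR$,
\[
\int_{\bT^d}e^{itN(x)}\,dx=\exp\Big(\frac{\lambda}{(1-\theta)\zeta(n)}\int_0^1\big(e^{itG_\theta(z)}-1\big)\,dz\Big)+o(1).
\]
\end{enumerate}
\end{theorem}

In particular, the hypothesis $a\le b(\ln\ln T)^{-4-\eps}$ of \cite[Theorem~1.2]{BFG} can be dropped, at the price of a variance that depends on $a/b$.

Central limit theorems for simultaneous approximation with fixed weights were obtained in \cite{DFV,BG19}. Our use of a tessellation and of cumulants comes from \cite{BG19,BFG1,BFG}. Poisson laws in multiplicative approximation were proved in \cite{BGpo} for minima over sparse sets of scales, whereas Theorem~\ref{th:2}(i) involves all scales.

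The closest precedent for Theorem~\ref{th:2}(iii) is the Cauchy law of Kesten \cite{Kes} and of Dolgopyat and Fayad \cite{DF2} for the discrepancy of toral translations relative to boxes; see \cite{DF1} for convex bodies. From \cite{DF2} we take the idea of writing the discrepancy as a sum over a Poisson process of small divisors with equidistributed phases. There the box and the starting point are also random. Here only $x$ is random, and we prove the Poisson approximation by another method.

\section{Outline of the Proof Strategy}

For a function $f$ on $\bR^n$ and a unimodular lattice $\Lambda$, let $\cS f(\Lambda):=\sum_{v\in\Lambda\setminus\{0\}}f(v)$ be the Siegel transform. We regard it as a function on $\bT^d$ by evaluating it at
\[
\Lambda_x:=\{(qx+p,q):\ p\in\bZ^d,\ q\in\bZ\}.
\]
In Section~\ref{sec:tess} we cut the domain into about $M$ tiles of volume about $b$, most of which are images of one tile under diagonal matrices. The lattice has about $bM$ points in the domain, and this explains the lower threshold in \eqref{eq:range}. The Fourier transform of a tile is concentrated on a set of volume about $1/b$. After Poisson summation, the discrepancy is therefore carried by about $M/b$ vectors of the dual lattice, and this explains the upper threshold.

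Section~\ref{sec:corr} collects the facts about the space of lattices that we use for the interior tiles. The boundary tiles and the smoothing errors are controlled by Fourier analysis on $\bT^d$ in Section~\ref{sec:moments}. The main estimate there is a variance inequality without logarithmic losses. It holds once the frequencies on the coordinate axes are removed. These frequencies form a one-dimensional problem, which we treat separately. Section~\ref{sec:approx} combines the estimates and reduces the problem to a smooth function on the interior tiles.

In Section~\ref{sec:cum} we compute the main term of every cumulant. We apply the result to $\Lambda_x$ when $b$ is bounded, and to its dual when $b\to\infty$ and $b=o(M)$.

When $b/M\to\infty$, the contribution of a dual vector oscillates with a frequency that can be a power of $T$. The correlation estimates of Section~\ref{sec:corr} do not reach such functions. In Section~\ref{sec:dual} we use instead the pairwise independence of the linear forms $k\cdot x$, together with an interpolation along the heat flow in $x_1$. The theorems are deduced in Section~\ref{sec:end}.

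We write $\bE$ for the integral over $\bT^d$ and $|\cdot|$ for the maximum norm. We put $\ee(s):=e^{2\pi is}$ and $\widehat f(\xi):=\int f(v)\ee(-\xi\cdot v)\,dv$. The notation $o_P(B)$ stands for a function whose ratio to $B$ tends to zero in measure.

\section{Tessellations}\label{sec:tess}

From now on $N=N_{a,b,T}$, $V=\Vol(\Omega_{a,b,T})$, and
\[
\Delta:=b-a,\quad \theta:=a/b,\quad \rho:=b/M,\quad R:=\max(1,\rho)^{1/n},\quad B:=(\Delta M/R)^{1/2}.
\]
The number $B$ will be the size of the fluctuations. Until Section~\ref{sec:end}, limits are taken as $T\to\infty$ under one of the assumptions
\[
\text{(A)}\quad b\ll1,\quad \Delta M\gg1;\qquad\qquad
\text{(B)}\quad a=0,\quad b\to\infty,\quad T/b\to\infty .
\]
In case (A) we have $b\ge\Delta\gg L^{-d}$, so that $L\sim\ln T$. In case (B),
\begin{equation}\label{eq:B}
B=b\rho^{-1/\alpha}=MR^{d/2}\qquad\text{if }\rho\ge1 .
\end{equation}

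For $v=(u,y)\in\bR^d\times\bR$, let $\Nm(v):=|u_1\cdots u_d\,y|$. On each orthant, the coordinates $\ell_i=-\ln|u_i|$ and $z=\Nm(v)$ satisfy $dv=d\ell\,dz$. Hence
\[
V=\frac{2^d}{d!}\int_a^b\Big(\ln_+^d(c^dT/z)-\ln_+^d(c^d/z)\Big)\,dz .
\]
It follows that $V\ll\Delta M$ whenever $L\ge1$, and that $V\sim\Delta M$ under (A) or (B).

Let $\mathsf v(y)$ be the volume of the section of the domain at height $y$, so that
\[
\bE N=\sum_{1\le q<T}\mathsf v(q),\qquad V=\int_1^T\mathsf v(y)\,dy,\qquad
\mathsf v(y)=\frac{2^d}{(d-1)!}\int_a^b\frac{\ln_+^{d-1}(c^dy/z)}{y}\,dz .
\]
If $a=0$, then $\mathsf v$ is bounded and non-increasing, so $\bE N-V=O(1)$. In general the last integrand is unimodal in $y\ge1$ and is $O((1+|\ln z|)^{d-1})$. This gives $\bE N-V=O(\Delta\ln^dL)$ in case (A). In both cases,
\begin{equation}\label{eq:mean}
\bE N=V+o(B).
\end{equation}

Let $F$ be the indicator function of $\{a\le\Nm(v)<b,\ |u_i|\le c,\ |y|<T\}$. Then $\cS F=2N$ almost everywhere. Fix a smooth even function $w\ge0$ supported in $\{e^{-1}<|u|<e\}$ with $\sum_{j\in\bZ}w(e^ju)=1$ for $u\ne0$, and put $W(u,y):=w(u_1)\cdots w(u_d)$. For $m\in\bZ^d$ we write
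\[
\sm m:=m_1+\dots+m_d,\qquad e^mu:=(e^{m_1}u_1,\dots,e^{m_d}u_d),\qquad D_m(u,y):=(e^mu,e^{-\sm m}y).
\]
Off the hyperplanes $u_i=0$ we have the smooth tessellation
\[
F=\sum_{m\in\bN_0^d}F_m,\qquad F_m:=F\cdot(W\circ D_m).
\]
To normalize the tiles, put
\[
\eps_m:=\min(1,e^{L-\sm m}),\qquad Q_m:=b\eps_me^{\sm m}\le T,\qquad \psi^{[m]}(u,y):=\psi(e^mu,y/Q_m).
\]
Then $F_m=\phi_m^{[m]}$, where
\begin{equation}\label{eq:tile}
\phi_m=W\cdot\one[\theta\le\eps_m\Nm<1]\cdot\one[|y|<T/Q_m]\cdot\prod_i\one[|u_i|\le ce^{m_i}].
\end{equation}
This function vanishes for $|y|>e^d$.

The interior tiles are indexed by
\[
\cB:=\big\{m\in\bN_0^d:\ m_i\ge\sqrt L\ \text{for all }i,\ \ \sm m\le L-\sqrt L\big\}.
\]
We have
\begin{equation}\label{eq:count}
2^d|\cB|\sim M,\qquad \sum_{m\in\bN_0^d\setminus\cB}\eps_m^{1/2}\ll L^{d-1/2}=o(M),
\end{equation}
and $|\cB\triangle(\cB+l)|=o(M)$ for each fixed $l\in\bZ^d$. Put
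\[
\omega:=\sum_{m\in\cB}W\circ D_m,\qquad F_g:=\omega\cdot g(\Nm/b)\quad\text{for }g:[0,\infty)\to\bR .
\]
For large $T$ and $m\in\cB$, the last two factors in \eqref{eq:tile} are redundant. Thus $\sum_{m\in\cB}F_m=F_g$ with $g=\one_{[\theta,1)}$. The function $\omega$ depends only on $\ell$, takes values in $[0,1]$, and satisfies $\int\omega\,d\ell=|\cB|$. It equals $0$ or $1$ outside a set of $\ell$ of measure $o(M)$.

\section{Correlations on homogeneous spaces}\label{sec:corr}

Let $X$ be the space of unimodular lattices in $\bR^n$, let $\mu$ be its invariant probability measure, and let $\nu$ be the distribution of $\Lambda_x$. Derivatives on $X$ are taken along the left action of $\mathrm{SL}_n(\bR)$.

\begin{theorem}[Bj\"orklund--Gorodnik {\cite[Theorem 1.1]{BGeq}}]\label{th:BG}
For every $r\ge1$ there are $k\in\bN$ and $\delta>0$ such that, for all $m^1,\dots,m^r\in\bN^d$ and $\Phi_1,\dots,\Phi_r\in C_c^\infty(X)$,
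\[
\Big|\int\prod_{i}\Phi_i\circ D_{m^i}\,d\nu-\prod_i\int\Phi_i\,d\mu\Big|\ll_r e^{-\delta\mathsf D}\prod_i\|\Phi_i\|_{C^k}.
\]
Here $\mathsf D$ is the minimum of all coordinates of the $m^i$ and of all $|m^i-m^j|$ with $i\ne j$.
\end{theorem}

Let $\Spr f(\Lambda)$ be the sum of $f$ over the primitive vectors of $\Lambda$. Then $\cS f=\Spr f^\Sigma$, where $f^\Sigma(v):=\sum_{j\ge1}f(jv)$.

\begin{theorem}[Siegel \cite{Sie}, Rogers \cite{Rog}]\label{th:Rogers}
Let $n\ge3$. For every even real function $f\in L^1\cap L^2(\bR^n)$,
\[
\int\Spr f\,d\mu=\frac1{\zeta(n)}\int f,\qquad \Var_\mu(\Spr f)=\frac2{\zeta(n)}\int f^2 .
\]
\end{theorem}

As a height function we use $\Upsilon(\Lambda):=\sum_{v\in\Lambda}e^{-\pi v\cdot v}$. It is smooth and proper, and $\Upsilon(\Lambda^*)=\Upsilon(\Lambda)$ for the dual lattice $\Lambda^*$. A ball of radius $r\ge1$ contains $O(r^n\Upsilon(\Lambda))$ points of $\Lambda$. Hence, for a Schwartz function $f$, the functions $\cS f$, $\Spr f$ and their derivatives are bounded by $\Upsilon$ times Schwartz seminorms of $f$. By \cite{Sch68} and \cite[Lemma~3.10]{EMM}, $\Upsilon\in L^p(\mu)$ for $p<n$. In particular,
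\begin{equation}\label{eq:ups}
\Upsilon\in L^{5/2}(\mu).
\end{equation}
Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The functions $\chi_A:=\chi(\Upsilon/L^A)$ have bounded $C^k$-norms.

We call a family of real functions $\Phi=\Phi_T\in C^\infty(X)$ \emph{tame} if $|\Phi|\le L^{O(1)}\Upsilon$ and each derivative of $\Phi$ is at most $(L\Upsilon)^{O(1)}$. We call it \emph{admissible} if it is also supported in $\{\Upsilon\le L^{O(1)}\}$. The involution $\Lambda\mapsto\Lambda^*$ preserves $\mu$ and both classes. Put
\[
Z(\Phi):=\sum_{m\in\cB}\Big(\Phi\circ D_m-\int\Phi\,d\mu\Big).
\]

\begin{lem}\label{l:transfer}
Let $\Phi$ be admissible, $r\ge1$ and $A>0$. For $m^1,\dots,m^r\in\cB$, the joint cumulants of $\Phi\circ D_{m^1},\dots,\Phi\circ D_{m^r}$ with respect to $\nu$ and to $\mu$ differ by $O(L^{-A})$. There is $C>0$ such that both are $O(L^{-A})$ when $\{m^1,\dots,m^r\}$ has diameter greater than $C\ln L$.
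\end{lem}

\begin{proof}
We use the clustering argument of \cite{BG19}. Put $K_0=0$ and $K_{j+1}=C'(K_j+\ln L)$, with $C'$ large. In the $j$-th graph on $\{1,\dots,r\}$, join $i$ and $i'$ if $|m^i-m^{i'}|\le K_j$. For some $j<r$, the $j$-th and $(j+1)$-th graphs have the same components. These clusters have diameter at most $rK_j$ and mutual distances greater than $K_{j+1}$.

A product of factors $\Phi\circ D_{m^i}$ from one cluster has the form $\Psi\circ D_m$, with $m$ in the cluster and $\|\Psi\|_{C^k}\le L^{O(1)}e^{O(K_j)}$. By Theorem~\ref{th:BG}, each mixed $\nu$-moment equals the product over the clusters of the corresponding $\mu$-moments, up to $O(L^{-A'})$. Here $A'$ is as large as we wish if $C'$ is large. The same holds for the mixed $\mu$-moments: add $(t,\dots,t)$ to all $m^i$, let $t\to\infty$, and use Theorem~\ref{th:BG} with $r=1$. This proves the first claim. If the diameter exceeds $rK_r$, there are at least two clusters. The second claim follows, because the joint cumulant of variables that split into two independent groups is zero.
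\end{proof}

\begin{cor}\label{c:transfer}
Let $\Phi$ be tame and $A>0$. Then
\[
\|Z(\Phi)\|_{L^2(\mu)}^2\ll M(\ln L)^d\|\Phi\|^2_{L^2(\mu)}+L^{-A},
\]
and for $s\ge L^{-A}$,
\[
\nu\big(|Z(\Phi)|>s\big)\le 8s^{-2}\|Z(\Phi)\|^2_{L^2(\mu)}+o(1).
\]
\end{cor}

\begin{proof}
The function $\Phi\chi_{A'}$ is admissible, and $\|\Phi-\Phi\chi_{A'}\|_{L^2(\mu)}\le L^{O(1)-A'/4}$ by \eqref{eq:ups}. Theorem~\ref{th:BG}, applied to $\chi(2\Upsilon/L^{A'})$, gives $\nu(\Upsilon\circ D_m>L^{A'})\ll L^{-A'}$ for $m\in\cB$. So for large $A'$, outside a set of $\nu$-measure $o(1)$, we have $\chi_{A'}\circ D_m=1$ for all $m\in\cB$. Now apply Lemma~\ref{l:transfer} with $r=1,2$ to $\Phi\chi_{A'}$, and use the Cauchy--Schwarz and Chebyshev inequalities.
\end{proof}

\section{Moments of Siegel transforms}\label{sec:moments}

\subsection{Fourier expansions}
Let $\bZ^d_*$ be the set of integer vectors with at least two non-zero coordinates. For $Y\in L^1(\bT^d)$, put
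\begin{equation}\label{eq:Pi}
\Pi Y:=Y-\bE Y-\sum_{i=1}^d\big(\bE(Y\,|\,x_i)-\bE Y\big).
\end{equation}
This is the projection onto the frequencies in $\bZ^d_*$. Let $f$ be a bounded Borel function with compact support, and let $\widetilde f(k;y)$ be its Fourier transform in $u$. Then, in $L^2(\bT^d)$,
\begin{equation}\label{eq:fourier}
\Pi\cS f(x)=\sum_{q\ne0}\sum_{k\in\bZ_*^d}\widetilde f(k;q)\,\ee(qk\cdot x).
\end{equation}
If $f$ is also smooth and $f(0)=0$, Poisson summation gives
\begin{equation}\label{eq:poisson}
\cS f(x)=\sum_{k\in\bZ^d}f_{(k)}(k\cdot x),\qquad f_{(k)}(\vartheta):=\sum_{k_0\in\bZ}\widehat f(k,k_0-\vartheta).
\end{equation}
The function $\Pi\cS f$ is obtained by keeping the terms with $k\in\bZ^d_*$ and subtracting their means. Moreover,
\begin{equation}\label{eq:L1}
\int_\bT|f_{(k)}|\le\int_\bR|\widehat f(k,\eta)|\,d\eta .
\end{equation}

\subsection{A variance inequality}
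For $P\in L^1(\bR^2)$, let
\[
\|P\|_*^2:=\int_{\bR^2}\sup\big\{|\widehat P(\xi')|^2:\ |\xi_1'|\ge|\xi_1|,\ |\xi_2'|\ge|\xi_2|\big\}\,d\xi .
\]
Comparing a sum with an integral, we get for all $\lambda_1,\lambda_2>0$
\begin{equation}\label{eq:sample}
\sum_{k_1k_2\ne0}|\widehat P(\lambda_1k_1,\lambda_2k_2)|^2\le(\lambda_1\lambda_2)^{-1}\|P\|_*^2 .
\end{equation}
Put $\mathsf s(q):=\sum_{j\ge1,\,j\mid q}j^{-1/2}$. For $Q>0$ and an interval $I\subset(0,Q]$,
\begin{equation}\label{eq:div}
\sum_{1\le q\le Q}\mathsf s(q)\ll Q,\qquad \sum_{q\in I}\mathsf s(q)\ll|I|+Q^{1/2}.
\end{equation}
Let $\cC:=\{e^{-2}\le|u_i|\le e^2,\ |y|\le e^n\}$. For a bounded Borel function $\psi$ supported in $\cC$, we define
\[
E(\psi,y):=\sum_{i<i'}\int_{\bR^{d-2}}\|\psi(\cdot,\cdot\,;u'',y)\|_*^2\,du'',\qquad
\|\psi\|_m^2:=\frac1{Q_m}\sum_{q\ne0}\mathsf s(q)E(\psi,q/Q_m).
\]
Here the section is taken in the variables $u_i,u_{i'}$, and $u''$ denotes the other coordinates of $u$. Each $\|\cdot\|_m$ is a seminorm.

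\begin{prop}\label{p:var}
For every finite family of such functions $\psi_m$, $m\in\bN_0^d$,
\[
\Big\|\Pi\cS\sum_m\psi_m^{[m]}\Big\|_{L^2(\bT^d)}^2\ll b\sum_m\eps_m\|\psi_m\|_m^2 .
\]
\end{prop}

\begin{proof}
Let $f=\sum_m\psi_m^{[m]}$. The coefficient of $\ee(h\cdot x)$ in \eqref{eq:fourier} is $\sum_{qk=h}\widetilde f(k;q)$. We estimate it by the Cauchy--Schwarz inequality with the weights $\gcd(k)^{-1/2}$, whose sum is $2\mathsf s(\gcd h)$. Since $\mathsf s(qj)\le\mathsf s(q)\mathsf s(j)$ and $j^{1/2}\mathsf s(j)\ll j^{2/3}$, we obtain
\begin{equation}\label{eq:gcd}
\|\Pi\cS f\|_2^2\ll\sum_{q\ne0}\mathsf s(q)\sum_{j\ge1}j^{2/3}\sum_{k\in j\bZ_*^d}|\widetilde f(k;q)|^2 .
\end{equation}

Next we separate the tiles. Let $f_l\in L^2(\bR)$, $l\ge0$, be supported in $e^{-l-2}\le|u|\le e^{-l+2}$. We claim that
\begin{equation}\label{eq:orth}
\begin{gathered}
\Big|\sum_l\widehat f_l(0)\Big|^2\ll\sum_le^l|\widehat f_l(0)|^2,\\
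\sum_{k\in j\bZ\setminus\{0\}}\Big|\sum_l\widehat f_l(k)\Big|^2\ll\ln(2j)\sum_l\sum_{k\in j\bZ\setminus\{0\}}|\widehat f_l(k)|^2 .
\end{gathered}
\end{equation}
The Cauchy--Schwarz inequality gives the first bound, and it handles the indices $l<\ln j+4$ in the second. The remaining $f_l$ are supported in $[-\frac1{4j},\frac1{4j}]$. Every $h\in L^2(\bR)$ supported there satisfies
\[
\sum_{k\in j\bZ}|\widehat h(k)|^2=j^{-1}\|h\|_2^2\qquad\text{and}\qquad|\widehat h(0)|^2\le(2j)^{-1}\|h\|_2^2,
\]
so the sum over $k\ne0$ is comparable to $j^{-1}\|h\|_2^2$. As the supports of the $f_l$ have bounded overlap, \eqref{eq:orth} follows.

Split the inner sum in \eqref{eq:gcd} according to the set $I=\{i:k_i\ne0\}$, and apply \eqref{eq:orth} in each coordinate. Choose $i<i'$ in $I$. In the other coordinates use the bounds $e^l|\widehat f_l(0)|^2\ll\|f_l\|_2^2$ and $\sum_{k\in\bZ}|\widehat f_l(k)|^2\ll\|f_l\|_2^2$. In the coordinates $i,i'$ use \eqref{eq:sample} with the spacings $je^{-m_i}$ and $je^{-m_{i'}}$. This gives
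\[
\sum_{k\in j\bZ_*^d}|\widetilde f(k;q)|^2\ll\frac{\ln^d(2j)}{j^2}\sum_me^{-\sm m}E(\psi_m,q/Q_m).
\]
The sum over $j$ in \eqref{eq:gcd} now converges, and $e^{-\sm m}Q_m=b\eps_m$.
\end{proof}

\subsection{Estimates for the tiles}

\begin{lem}\label{l:planar}
Let $w_1,w_2$ be functions of total variation $O(1)$ supported in $\{e^{-1}\le|u|\le e\}$, and let $P_\tau(u):=w_1(u_1)w_2(u_2)\one[|u_1u_2|<\tau]$. Then
\[
\|P_\tau\|_*\ll1,\qquad \|P_\tau-P_{\tau'}\|_*^2\ll|\tau-\tau'|,\qquad \|P_\tau-P_\tau(\cdot-z)\|_*^2\ll|z| .
\]
\end{lem}

\begin{proof}
It suffices to work in the positive quadrant. For $\tau\asymp1$ and an amplitude $h$ of bounded variation supported on $u\asymp1$, van der Corput's lemma gives
\begin{equation}\label{eq:vdc}
\int h(u)\,\ee(-\xi_1u-\xi_2\tau/u)\,du\ll(1+|\xi|)^{-1/2}.
\end{equation}
Here one uses the first derivative test if $|\xi_1|$ is much larger than $|\xi_2|$, and the second derivative test otherwise. In particular, $\partial_\tau\widehat P_\tau(\xi)\ll(1+|\xi|)^{-1/2}$.

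If $|\xi_2|\ge\max(1,|\xi_1|)$, integrate by parts in $u_2$. Then $-2\pi i\xi_2\widehat P_\tau(\xi)$ is the difference of an integral of the form \eqref{eq:vdc} and of
\[
\int\ee(-\xi_2u_2)\Big(\int_0^{\tau/u_2}w_1(u_1)\ee(-\xi_1u_1)\,du_1\Big)dw_2(u_2)\ll(1+|\xi_1|)^{-1}.
\]
By symmetry, for all $\xi$,
\[
\widehat P_\tau(\xi)\ll\mathsf w(\xi):=(1+|\xi|)^{-3/2}+(1+|\xi_1|)^{-1}(1+|\xi_2|)^{-1}.
\]
This proves the first bound, and it remains to consider $|\tau-\tau'|\le\delta\le1$ and $|z|\le\delta\le1$. We have
\[
\widehat P_\tau(\xi)-\widehat P_{\tau'}(\xi)\ll\mathsf w_\delta(\xi):=\min\big(\delta(1+|\xi|)^{-1/2},\mathsf w(\xi)\big).
\]
For the shift we may assume $z=(z_1,0)$. Then
\[
|1-\ee(z_1\xi_1)|\,\mathsf w(\xi)\ll\mathsf w_\delta(\xi)+(\delta^{-1}+|\xi_1|)^{-1}(1+|\xi_2|)^{-1}.
\]
These majorants are non-increasing in $|\xi_1|$ and $|\xi_2|$, and the integrals of their squares are $O(\delta)$.
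\end{proof}

\begin{lem}\label{l:tiles}
The following estimates hold uniformly in $m$.
\begin{enumerate}
\item[(i)] $\|\phi_m\|_m^2\ll1-\theta$.
\item[(ii)] $\|W\cdot\one[\tau'\le\Nm<\tau]\|_m^2\ll\tau-\tau'$ for $0\le\tau'<\tau\le2$.
\item[(iii)] $\|\phi_m-\phi_m(\cdot-z)\|_m^2\ll1/r$ if $a=0$, $1\le r\le T^{1/2}$ and $|z|\le1/(10r)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:tile}, a planar section of $\phi_m$ is a bounded multiple of $P_{\tau_1}-P_{\theta\tau_1}$, where $\tau_1=(\eps_m|y|\prod|u''_l|)^{-1}$. The function $P_\tau$ depends only on $\min(\tau,e^2)$. So Lemma~\ref{l:planar} gives $E(\phi_m,y)\ll1-\theta$, and (i) follows from \eqref{eq:div}. In (ii) the same argument gives $E\ll1-\tau'/\tau$, and $E=0$ for $|y|>e^d\tau$.

For (iii) we shift one coordinate at a time. A shift of $u_i$ or $u_{i'}$ is covered by Lemma~\ref{l:planar}. The function $\min(\tau_1,e^2)$ is uniformly Lipschitz in $(u'',y)$ on $\cC$, so the change of $\tau_1$ under the other shifts contributes $O(1/r)$ to $E$. So does the change of the factors $w(u_l'')\one[|u_l''|\le ce^{m_l}]$, since they have bounded variation. Finally, $\one[|y|<T/Q_m]$ changes at $y=q/Q_m$ only if $q$ is within $T/r$ of $\pm T$, and this matters only when $Q_m\gg T$. For these $q$ we use $E\ll1$. By \eqref{eq:div} they contribute $O(T^{-1}(T/r+T^{1/2}))=O(1/r)$.
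\end{proof}

\begin{lem}\label{l:boundary}
Let $a=0$, $1\le r\le T^{1/2}$ and $\mathcal A\subset\bN_0^d$. Put $S:=\sum_{m\in\mathcal A}\eps_m^{1/2}$. Then
\[
\bE\Big|\Pi\cS\sum_{m\in\mathcal A}F_m\Big|\ll(bS/r)^{1/2}+r^{d/2}S .
\]
\end{lem}

\begin{proof}
The series $\sum_m\cS F_m$ converges in $L^1(\bT^d)$, so we may assume that $\mathcal A$ is finite. Fix a smooth probability density $\kappa$ on $\{|z|\le1/10\}$, and put $r_m:=r\eps_m^{1/2}$. Let $\psi_m$ be the convolution of $\phi_m$ with $r_m^n\kappa(r_m\cdot)$ if $r_m\ge1$, and let $\psi_m=0$ otherwise. Lemma~\ref{l:tiles} and Minkowski's inequality give $\|\phi_m-\psi_m\|_m^2\ll1/r_m$. By Proposition~\ref{p:var}, these differences contribute $O((bS/r)^{1/2})$.

Now let $r_m\ge1$. Let $\lambda_m$ be the product of $e^{-\sm m}$ times the counting measure on $e^{-m}\bZ^d$ with Lebesgue measure on $\bR$. By \eqref{eq:L1},
\[
\bE|\Pi\cS\psi_m^{[m]}|\le2\int|\widehat\phi_m(\xi)\,\widehat\kappa(\xi/r_m)|\,d\lambda_m(\xi).
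\]
We have $\lambda_m(|\xi|\le2s)\ll s^n$ for $s\ge1$. Parseval's identity gives $\int|\widehat h|^2d\lambda_m\ll\|h\|_2^2$ for $h$ supported in $\cC$. Apply this to $h=\phi_m-\phi_m(\cdot-z)$, where $z$ has length $1/(20s)$ and is parallel to a coordinate axis. Since $\phi_m$ has bounded variation on all lines parallel to the axes, $\|h\|_2^2\ll1/s$. Therefore
\[
\int_{s\le|\xi|\le2s}|\widehat\phi_m|^2d\lambda_m\ll s^{-1},\qquad\text{and so}\qquad
\int_{s\le|\xi|\le2s}|\widehat\phi_m|\,d\lambda_m\ll s^{d/2}.
\]
Summing over dyadic $s$ gives $\bE|\Pi\cS\psi_m^{[m]}|\ll r_m^{d/2}\le r^{d/2}\eps_m^{1/2}$.
\end{proof}

\subsection{Frequencies on the axes}
The next lemma is a uniform version of an argument of Schmidt \cite{Sch60}.

\begin{lem}\label{l:schmidt}
Let $\psi:\bN\to[0,\infty)$ be non-increasing with finite support, and let $\Psi:=2\sum_q\psi(q)$. For $x\in\bT$, let $Y(x)$ count the pairs $(p,q)\in\bZ\times\bN$ with $|qx-p|<\psi(q)$. Then $\bE Y=\Psi$ and
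\[
\bE|Y-\Psi|\ll\big(\Psi\ln(2+\Psi)\big)^{1/2}.
\]
\end{lem}

\begin{proof}
The formula for $\bE Y$ is immediate. We may assume that $\Psi>0$. Let $J=\lceil\Psi\rceil$, and let $Y'$ count the pairs with $\gcd(p,q)\le J$. The expected number of pairs with $\gcd(p,q)=j$ is at most $j^{-1}\sum_{q}2\psi(jq)\le\Psi/j^2$. Hence $\bE(Y-Y')\le\Psi/J\le\Psi^{1/2}$.

In $\bE Y'^2$, the terms with $p/q=p'/q'$ contribute at most $\sum_{j\le J}2j\,\Psi/j^2\ll\Psi\ln(2J)$. To treat the others, fix $q,q'$ and put $j=\gcd(q,q')$. As $p$ runs modulo $q$ and $p'$ runs over $\bZ$, the difference $p/q-p'/q'$ takes each value in $(j/qq')\bZ$ exactly $j$ times. The overlap of two intervals of radii $\psi(q)/q$ and $\psi(q')/q'$ is an even function of this difference. It is non-increasing on $[0,\infty)$ and has integral $4\psi(q)\psi(q')/qq'$. So the non-zero differences contribute at most $4\psi(q)\psi(q')$. Thus $\bE Y'^2\le\Psi^2+O(\Psi\ln(2J))$, and
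\[
\bE(Y'-\Psi)^2\ll\Psi\ln(2J)+\Psi^2/J\ll\Psi\ln(2+\Psi).\qedhere
\]
\end{proof}

\begin{lem}\label{l:axes}
Let $\mathsf A(x_1):=\bE(N\,|\,x_1)-\bE N$.
\begin{enumerate}
\item[(i)] If $L^{-d}\ll b\le L^n$, then $\bE|\mathsf A|\ll(\Delta L\ln L)^{1/2}$.
\item[(ii)] If $a=0$ and $1\le b\le T$, then $\mathsf A(x_1)\ll_{x_1}(1+L)(\ln T)^{21/20}$ for almost every $x_1$.
\end{enumerate}
In particular, $\mathsf A=o_P(B)$ under \textup{(A)} or \textup{(B)}.
\end{lem}

\begin{proof}
Write $|u_2\cdots u_d|=c^{d-1}e^{-t}$. Under Lebesgue measure on $[-c,c]^{d-1}$, the variable $t$ has density
\[
\varrho(t)=\frac{(2c)^{d-1}}{(d-2)!}\,t^{d-2}e^{-t}\,\one[t>0].
\]
Let $\mathcal D_t$ be the function $Y-\Psi$ of Lemma~\ref{l:schmidt} for $\psi(q)=\min(c,bc^{1-d}e^t/q)\one[q<T]$. Integrating over $x_2,\dots,x_d$ gives
\[
\mathsf A=\int_\bR\mathcal D_t\,\big(\varrho(t)-\varrho(t-\ln\theta)\big)\,dt,
\]
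where the second term is absent if $\theta=0$. In case (i) we have $\ln T\ll L$, so that $\bE|\mathcal D_t|\ll(bL\ln L)^{1/2}e^{2t_+/3}$. Moreover,
\[
\int_\bR e^{2t_+/3}\,|\varrho(t)-\varrho(t-\ln\theta)|\,dt\ll1-\theta .
\]
This proves (i), since $(1-\theta)b^{1/2}\le\Delta^{1/2}$.

In case (ii), $\bE(N\,|\,x_1)=\sum_{q<T}h_q(qx_1)$, where $h_y$ is the periodization of
\[
u\mapsto\one[|u|\le c]\int_{\ln(c^{d-1}y|u|/b)}^\infty\varrho(t)\,dt .
\]
The function $h_y$ has total variation $O(1)$. Its derivative $\partial_yh_y$ has total variation $O(1/y)$ and vanishes for $y<b$. We write
\[
\sum_{q<T}h_q(qx_1)=\sum_{q<T}h_T(qx_1)-\int_b^T\sum_{q\le y}\partial_yh_y(qx_1)\,dy .
\]
By Koksma's inequality \cite[Chapter~2]{KN}, $\mathsf A(x_1)\ll(1+L)\max_{Q\le T}\mathrm{Disc}_Q(x_1)$. Here $\mathrm{Disc}_Q(x_1)$ is the unnormalized discrepancy of $x_1,2x_1,\dots,Qx_1$. A theorem of Khinchin (\cite{Kh}; see also \cite{Beck}) gives $\mathrm{Disc}_Q(x_1)\ll_{x_1,\eps}(\ln2Q)^{1+\eps}$ for almost every $x_1$. This proves (ii).

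If $b\le L^n$, then $R\ll L^{1/3}$ and $B^2\gg\Delta L^{5/3}$, so the bound in (i) is $o(B)$. If $b>L^n$, then \eqref{eq:B} gives $B\gg b^{1/3}L^{4/3}\ge b^{1/12}L^{25/12}$. In that case $\ln T\ll L\ln b$, so the bound in (ii) is $o(B)$.
\end{proof}

\section{Approximation by smooth compactly supported functions}\label{sec:approx}

We now replace $\one_{[\theta,1)}$ by a smooth function $g$. In case (A), put $\delta=(1-\theta)/L$. Let $g$ be the average of $\one_{[\tau',\tau)}$ over $\tau'\in(\theta,\theta+\delta)$ and $\tau\in(1-\delta,1)$, taken with rescaled copies of a fixed smooth bump function. In case (B), fix a smooth even probability density $\kappa_1$ supported in $[-1/2,1/2]$. For a parameter $K\ge1$, put
\begin{equation}\label{eq:g}
g(z):=\int\one\Big[z<1+\frac{s}{KR}\Big]\kappa_1(s)\,ds .
\end{equation}
We always let $T\to\infty$ first and $K\to\infty$ afterwards.

\begin{prop}\label{p:reduce}
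We have
\[
N-V=\tfrac12\Pi\cS F_g+\mathcal R+o_P(B).
\]
In case \textup{(A)} one can take $\mathcal R=0$. In case \textup{(B)}, $\|\mathcal R\|_2\ll K^{-1/2}B$ with a constant independent of $K$.
\end{prop}

\begin{proof}
By \eqref{eq:mean}, \eqref{eq:Pi} and Lemma~\ref{l:axes}, $N-V=\frac12\Pi\cS F+o_P(B)$. If $\rho\le1$, then Proposition~\ref{p:var}, Lemma~\ref{l:tiles}(i) and \eqref{eq:count} give
\[
\Big\|\Pi\cS\sum_{m\notin\cB}F_m\Big\|_2^2\ll\Delta\sum_{m\notin\cB}\eps_m=o(B^2).
\]
If $\rho>1$, we apply Lemma~\ref{l:boundary} with $r=R\le T^{1/3}$. By \eqref{eq:B} and \eqref{eq:count}, the same function has $L^1$-norm $o(B)$.

Finally, $g-\one_{[\theta,1)}$ is an average of signed sums of at most two indicator functions of intervals of length at most $\delta$. In case (B) we take $\delta=1/(KR)$. By Proposition~\ref{p:var} and Lemma~\ref{l:tiles}(ii), passing to $g$ causes an error of $L^2$-norm $O((\delta bM)^{1/2})$. This is $O(L^{-1/2}B)$ in case (A) and $O(K^{-1/2}B)$ in case (B).
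\end{proof}

\begin{lem}\label{l:noPi}
Assume \textup{(A)}, or \textup{(B)} with $b\le M$, and put $f:=W\cdot g(\Nm/b)$. Then $\cS f$ is tame, and $\Pi\cS F_g(x)=Z(\cS f)(\Lambda_x)+o_P(1)$.
\end{lem}

\begin{proof}
Every Schwartz seminorm of $f$ is at most $L^{O(1)}$, so $\cS f$ is tame. We have $F_g=\sum_{m\in\cB}f\circ D_m$. For $m\in\cB$, the mean of $\cS(f\circ D_m)$ is the Riemann sum
\[
e^{-\sm m}\sum_{q\ne0}\widetilde f(0;e^{-\sm m}q)=\int f+O\big(L^{O(1)}e^{-\sqrt L}\big),
\]
and $\int f=\int\cS f\,d\mu$. Now apply \eqref{eq:poisson} and \eqref{eq:L1} to $f\circ D_m$. The terms with $k\ne0$ on the $i$-th axis have total $L^1$-norm at most $L^{O(1)}e^{m_i-\sm m}\le L^{O(1)}e^{-\sqrt L}$. Summing over $\cB$ proves the lemma.
\end{proof}

\section{Estimating the cumulants}\label{sec:cum}

\begin{prop}\label{p:cum}
Let $M^{-1}\ll\beta\ll1$, and put $s:=(\beta M)^{1/2}$. Let $h=h_T$ be a smooth even real function on $\bR^n$ with $|h|\ll1$, each of whose derivatives is at most $L^{O(1)}$. Assume that its support $S$ has volume $O(\beta)$ and lies in a fixed compact subset of $\{u_1\cdots u_d\ne0\}$. Put
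\[
\Phi(\Lambda):=\tfrac12\Spr h(\Lambda),\qquad H:=\sum_{m\in\cB}h\circ D_m .
\]
Then, locally uniformly in $t$,
\begin{equation}\label{eq:ID}
\int e^{itZ(\Phi)/s}\,d\nu=\exp\Big(\frac1{2\zeta(n)}\int_{\bR^n}\cE(tH/s)\Big)+o(1).
\end{equation}
The same holds for $\Phi(\Lambda):=\frac12\Spr h(\Lambda^*)$ and $H:=\sum_{m\in\cB}h\circ D_m^{-1}$.
\end{prop}

\begin{proof}
Since $(D_m\Lambda)^*=D_m^{-1}\Lambda^*$, the two cases have the same proof. We treat the first.

For a symmetric set $S'$, let $n_{S'}(\Lambda)$ be the number of pairs $\pm v$ of primitive vectors of $\Lambda$ in $S'$. If $\Vol(S')\ll\beta$, Theorem~\ref{th:Rogers} gives
\begin{equation}\label{eq:fact}
\int n_{S'}\,d\mu\ll\beta,\qquad \int n_{S'}(n_{S'}-1)\,d\mu\ll\beta^2 .
\end{equation}
We have $|\Phi|\ll n_S\ll\Upsilon$. By \eqref{eq:fact} and \eqref{eq:ups},
\[
\int_{\{n_S\ge2\}}n_S^{9/4}\,d\mu\le\Big(\int_{\{n_S\ge2\}}n_S^2\,d\mu\Big)^{1/2}\Big(\int n_S^{5/2}\,d\mu\Big)^{1/2}\ll\beta .
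\]
Put $U:=(\ln L)^{5d}$ and $\Phi':=\Phi\cdot\chi(|\Phi|/U)\cdot\chi_A$, with $A$ large and fixed. Then $\Phi'$ is admissible, $|\Phi'|\le2U$, and
\[
\|\Phi-\Phi'\|^2_{L^2(\mu)}\ll\beta U^{-1/4}+L^{-A/2}\ll\beta U^{-1/4}.
\]
By Corollary~\ref{c:transfer}, $Z(\Phi-\Phi')/s$ tends to zero in $L^2(\mu)$ and in $\nu$-measure. So we may replace $\Phi$ by $\Phi'$ in \eqref{eq:ID}. The $\nu$-mean of $Z(\Phi')$ is $o(1)$. We claim that its cumulants of order $r\ge2$ satisfy
\begin{equation}\label{eq:cum}
\Cum_r^\nu\big(Z(\Phi')\big)=\frac1{2\zeta(n)}\int H^r+o(s^r).
\end{equation}

For $r=2$ this follows from Lemma~\ref{l:transfer}, because $\|Z(\Phi)\|_{L^2(\mu)}^2=(2\zeta(n))^{-1}\int H^2$ by Theorem~\ref{th:Rogers}. Let $r\ge3$. By Lemma~\ref{l:transfer}, it suffices to sum the joint $\mu$-cumulants over the $O(M(\ln L)^{dr})$ tuples $m^1,\dots,m^r\in\cB$ of diameter at most $C\ln L$. Every mixed moment of the functions $\Phi'\circ D_{m^i}$ is $O(U^r\beta)$. Hence their joint cumulant is
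\[
\int\prod_i\Phi'\circ D_{m^i}\,d\mu+O\big(U^{O(1)}\beta^2\big).
\]
Let $S':=\bigcup_iD_{m^i}^{-1}S$. If $n_{S'}(\Lambda)\le1$ and $\Upsilon(D_{m^i}\Lambda)\le L^A$ for all $i$, then
\[
\prod_i\Phi'(D_{m^i}\Lambda)=\tfrac12\Spr\Big(\prod_ih\circ D_{m^i}\Big)(\Lambda).
\]
The remaining lattices have measure $O(\beta^2)$, and by \eqref{eq:fact} the integrals of both sides over them are $O(U^r\beta^2)$. Thus the joint cumulant equals
\[
\frac1{2\zeta(n)}\int\prod_ih\circ D_{m^i}+O\big(U^{O(1)}\beta^2\big).
\]
The last integral vanishes unless the tuple has bounded diameter, so the main terms add up to $(2\zeta(n))^{-1}\int H^r$. Since $s\gg1$, the errors add up to
\[
M\beta^2(\ln L)^{O(1)}=s^3(\beta/M)^{1/2}(\ln L)^{O(1)}=o(s^r).
\]
This proves \eqref{eq:cum}.

The main term in \eqref{eq:ID} is the characteristic function of a centered law whose cumulants are $(2\zeta(n))^{-1}\int(H/s)^r$, $r\ge2$. The function $H$ is bounded and its support has volume $O(s^2)$, so these cumulants are $O(1)^r$. Along any subsequence on which they all converge, the limiting moments therefore determine a unique law. Now \eqref{eq:ID} follows from \eqref{eq:cum} by the method of moments.
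\end{proof}

Put $g^\Sigma(z):=\sum_{j\ge1}g(j^nz)$. The function $F_g(j\,\cdot)$ has $L^2$-norm $j^{-n/2}\|F_g\|_2$, which is summable in $j$. For fixed $j$, the functions $\omega(j\,\cdot)$ and $\omega$ agree outside a set of $\ell$ of measure $o(M)$. By dominated convergence,
\begin{equation}\label{eq:Sigma}
\big\|F_g^\Sigma-\omega\cdot g^\Sigma(\Nm/b)\big\|_2=o(\|F_g\|_2),\qquad \|F_g\|_2^2\sim2bM\|g\|_2^2 .
\end{equation}

\begin{prop}\label{p:A}
Under \textup{(A)}, locally uniformly in $t$,
\[
\bE\,e^{it(N-V)/B}=\exp\Big(\frac{bM}{\zeta(n)}\int_0^1\cE\big(tG_\theta(z)/B\big)\,dz\Big)+o(1).
\]
\end{prop}

\begin{proof}
By Proposition~\ref{p:reduce} and Lemma~\ref{l:noPi}, $N-V=\frac12Z(\cS f)+o_P(B)$. For fixed $J$, the function $h:=\sum_{j\le J}f(j\,\cdot)$ satisfies the assumptions of Proposition~\ref{p:cum} with $\beta=\Delta$ and $s=B$. By Theorem~\ref{th:Rogers},
\[
\|Z(\cS f-\Spr h)\|_{L^2(\mu)}\ll\|F_g^\Sigma-H\|_2\le\sum_{j>J}j^{-n/2}\|F_g\|_2\ll J^{-1/2}B .
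\]
By Corollary~\ref{c:transfer}, replacing $\cS f$ by $\Spr h$ changes the characteristic function by an amount whose upper limit tends to zero as $J\to\infty$.

Since $|\cE(z)-\cE(z')|\le|z-z'|(|z|+|z'|)$, the exponent in \eqref{eq:ID} is a Lipschitz function of $H/s$ on bounded subsets of $L^2(\bR^n)$. By \eqref{eq:Sigma} and the choice of $g$, we may therefore replace $H$ by $\omega\cdot G_\theta(\Nm/b)$, with an error $O(J^{-1/2})+o(1)$. The properties of $\omega$ give
\[
\int_{\bR^n}\cE\big(t\omega\,G_\theta(\Nm/b)/B\big)=2bM\int_0^1\cE(tG_\theta/B)+o(1).
\]
It remains to let $J\to\infty$.
\end{proof}

\begin{prop}\label{p:B}
Assume \textup{(B)} and $\rho\to0$. Then $(N-V)/B$ converges in distribution to the centered normal law with variance $\sigma^2$.
\end{prop}

\begin{proof}
Fix $K$. By Proposition~\ref{p:reduce} and Lemma~\ref{l:noPi}, $N-V=\frac12Z(\cS f)+\mathcal R+o_P(B)$. By Theorem~\ref{th:Rogers} and \eqref{eq:Sigma},
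\begin{equation}\label{eq:norm}
\big\|\tfrac12Z(\cS f)\big\|_{L^2(\mu)}=\big(\sigma+O(K^{-1/2})+o(1)\big)B .
\end{equation}
Here $R=1$, so $\phi:=W\cdot g(\Nm)$ is a fixed function in $C_c^\infty(\bR^n)$. We have $\widehat f(\xi,\eta)=b\,\widehat\phi(\xi,b\eta)$, and Poisson summation gives
\[
\cS f(\Lambda)-\int f=\Spr\big(\widehat f^{\,\Sigma}\big)(\Lambda^*).
\]

Consider the norm $\|\psi\|_\sharp:=\sum_{l\in\bZ^d}\|\psi\cdot(W\circ D_l)\|_2$. The supports of the functions $W\circ D_l$ have bounded overlap. Therefore
\[
\Big\|\sum_{m\in\cB}\psi\circ D_m^{-1}\Big\|_2\ll M^{1/2}\|\psi\|_\sharp,\qquad \|\psi(j\,\cdot)\|_\sharp\ll j^{-n/2}\|\psi\|_\sharp .
\]
The norm is finite on Schwartz functions, and hence on $\widehat\phi^{\,\Sigma}$. Given $\eps>0$, we can thus choose an even real $\psi\in C_c^\infty(\{\xi_1\cdots\xi_d\ne0\})$ with $\|\widehat\phi^{\,\Sigma}-\psi\|_\sharp\le\eps$. Put $h(\xi,\eta):=\psi(\xi,b\eta)$ and $\Phi(\Lambda):=\frac12\Spr h(\Lambda^*)$. By Theorem~\ref{th:Rogers},
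\begin{equation}\label{eq:dualapprox}
\big\|Z\big(\tfrac12\cS f-b\Phi\big)\big\|_{L^2(\mu)}\ll b\,(M/b)^{1/2}\eps=\eps B .
\end{equation}

Proposition~\ref{p:cum} applies with $\beta=1/b$ and $s=B/b=\rho^{-1/2}\to\infty$. Since $H$ is bounded, the exponent in \eqref{eq:ID} equals $-\frac12t^2\|Z(\Phi)/s\|^2_{L^2(\mu)}+o(1)$. By \eqref{eq:norm} and \eqref{eq:dualapprox}, the last norm is $\sigma+O(K^{-1/2}+\eps)+o(1)$. Corollary~\ref{c:transfer} transfers \eqref{eq:dualapprox} to $\nu$. We conclude by letting $\eps\to0$ and $K\to\infty$.
\end{proof}

\section{Short vectors of the dual lattice}\label{sec:dual}

In this section we assume (B) and $\rho\to\lambda\in(0,\infty]$. Then $R\asymp\rho^{1/n}$ and $B\asymp b\rho^{-1/\alpha}$. We take $g$ from \eqref{eq:g} and put $\phi:=W\cdot g(\Nm)$. Implied constants may depend on $K$ unless we say otherwise.

\subsection{The Voronoi expansion}
The function $\cJ$ is the kernel in Voronoi's formula for the $n$-fold divisor problem, and its asymptotic behavior is classical. We derive it together with the bounds that we need.

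\begin{lem}\label{l:kernel}
Off the coordinate hyperplanes, the Fourier transform of $\one[\Nm<1]$ is a continuous function $\cJ(\Nm\xi)$. It satisfies $\cJ(z)\ll z^{-1/\alpha}$ for all $z>0$, and
\begin{equation}\label{eq:J}
\cJ(z)=\frac{z^{-1/\alpha}}{\pi\sqrt n}\Big(\cos\big(2\pi nz^{1/n}+\tfrac{(n-3)\pi}4\big)+o(1)\Big)\qquad\text{as }z\to\infty .
\end{equation}
For every $A>0$,
\begin{equation}\label{eq:decay}
\widehat\phi(\xi)\ll_A(1+|\xi|)^{-(n+1)/2}(1+|\xi|/R)^{-A}.
\end{equation}
Finally, $\sum_{m\in\bZ^d}\widehat\phi(D_m^{-1}\xi)=g^*(\Nm\xi)$ for $\Nm\xi\neq0$, where, with $\tau_s=1+s/(KR)$,
\begin{equation}\label{eq:gstar}
g^*(z):=\int\tau_s\,\cJ(\tau_sz)\,\kappa_1(s)\,ds\ll z^{-1/\alpha}(1+z/R^n)^{-2}.
\end{equation}
\end{lem}

\begin{proof}
Let $W_1$ be smooth and vanish when $u$ is outside a compact subset of $(\bR\setminus\{0\})^d$. The hypersurfaces $\{\Nm=\tau\}$ have non-zero Gaussian curvature. The divergence theorem and the method of stationary phase \cite[\S7.7]{Hor} show that the Fourier transform of $W_1\one[\Nm<\tau]$ is $O((1+|\xi|)^{-(n+1)/2})$, uniformly for $\tau\in[1/2,2]$.

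Take $\tau=1$ and $\xi=(r,\dots,r)$ with $r\to\infty$. The stationary points are $\pm(1,\dots,1)$. Near $(1,\dots,1)$ write $v_i=e^{t_i}$ with $\sum t_i=0$, so that $\sum v_i=n+\frac12\sum t_i^2+\cdots$. This point contributes
\[
\frac{i}{2\pi r\sqrt n}\,r^{-d/2}\,\ee(-nr)\,e^{-i\pi d/4}\,\big(W_1(1,\dots,1)+o(1)\big).
\]
For real even $W_1$, the other point contributes the complex conjugate.

We apply this to the decomposition $\one[\Nm<1]=\sum_{m\in\bZ^d}(W\one[\Nm<1])\circ D_m$. For $\xi=(r,\dots,r)$ we have $|D_m^{-1}\xi|\ge re^{|m|/d}$. So the Fourier transform of the $m$-th term at $\xi$ is $O((re^{|m|/d})^{-(n+1)/2})$. In the same way the series of Fourier transforms converges locally uniformly off the coordinate hyperplanes. Its sum is invariant under the diagonal matrices of determinant $\pm1$, and so depends only on $z=\Nm\xi$. Since $z^{1/\alpha}=r^{(n+1)/2}$, the bound for $\cJ$ follows. Dominated convergence and $\sum_mW\circ D_m=1$ give \eqref{eq:J}.

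A derivative of $\phi$ of order $A$ is a finite sum of terms $W_1\,g^{(j)}(\Nm)$ with $j\le A$. Each $g^{(j)}$ is an integral of the functions $\one_{[0,\tau)}$, $\tau\in[1/2,2]$, against a signed measure of total variation $O(R^j)$. This proves \eqref{eq:decay}. The last assertion follows by summing over $m$ as above.
\end{proof}

Put
\[
\gamma(z):=\rho^{1/\alpha}g^*(\rho z),\qquad \Gamma_T(z):=\sum_{j\ge1}\gamma(j^nz).
\]
By \eqref{eq:gstar},
\begin{equation}\label{eq:major}
|\gamma(z)|+|\Gamma_T(z)|\ll z^{-1/\alpha}(1+z)^{-2},
\end{equation}
and this majorant is integrable on $(0,\infty)$. For $k\in\bZ^d$ with no zero coordinate, let
\[
l(k):=\big(\lfloor\ln(|k_i|/R)\rfloor\big)_{i\le d},\qquad \delta_k:=\big(M|k_1\cdots k_d|\big)^{-1}.
\]
Let $\cK$ be the set of those $k$ with $k_1>0$ and $l(k)\in\cB$, and let $\cK^{\rm pr}$ be the set of its primitive elements. For each $l$ and $j$, the sum of $\delta_k$ over all $k$ with $l(jk)=l$ is $O(1/M)$. By M\"obius inversion and dominated convergence,
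\begin{equation}\label{eq:mass}
2\sum_{k\in\cK^{\rm pr}}\delta_k\to\frac1{\zeta(d)} .
\end{equation}
For $\Gamma\in L^1(0,\infty)$, let $\cX(\Gamma)$ be the function
\begin{equation}\label{eq:X}
x\mapsto\sum_{k\in\cK^{\rm pr}}\ \sum_{p/q\in\mathbb Q}\Gamma\big(q^n|k\cdot x-p/q|/\delta_k\big)
\end{equation}
minus its mean. The fractions are in lowest terms. Those with denominator $q$ contribute $O(q^{-d}\|\Gamma\|_1)$ in $L^1(\bT^d)$, so $\bE|\cX(\Gamma)|\ll\|\Gamma\|_1$.

\begin{lem}\label{l:dual}
The difference $(2b\rho^{-1/\alpha})^{-1}\Pi\cS F_g-\cX(\Gamma_T)$ tends to zero in $L^1(\bT^d)$.
\end{lem}

\begin{proof}
We use \eqref{eq:poisson} and \eqref{eq:L1} with
\[
\widehat F_g(k,\eta)=\sum_{m\in\cB}b\,\widehat\phi\big(D_m^{-1}(k,b\eta)\big).
\]
For any $m\in\bZ^d$, \eqref{eq:decay} shows that the integral over $\eta$ of the modulus of the $m$-th term is
\[
\ll\prod_{i=1}^de^{-m_i}\big(1+e^{-m_i}|k_i|\big)^{-1/2}\big(1+e^{-m_i}|k_i|/R\big)^{-1}.
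\]
For $m\in\cB$, the sum of this bound over all $k$ with a zero coordinate is $O(e^{-\sqrt L}R^{d/2})$. For any $m$, its sum over all $k$ with $l(k)=l$ is $O(R^{d/2}e^{-|l-m|/2})$. So we may replace the condition $m\in\cB$ by the condition $l(k)\in\cB$, with $m$ running over all of $\bZ^d$. The error in $L^1(\bT^d)$ is
\[
\ll R^{d/2}\Big(e^{-\sqrt L}M+\sum_{l\in\bZ^d}e^{-|l|/2}\,|\cB\triangle(\cB+l)|\Big)=o(R^{d/2}M)=o(B).
\]
The complete sum over $m$ is $b\,g^*(b\Nm(k,\eta))=b\rho^{-1/\alpha}\gamma(|\eta|/\delta_k)$. Combining $k$ with $-k$, we see that $(2b\rho^{-1/\alpha})^{-1}\Pi\cS F_g$ equals
\[
\sum_{k\in\cK}\sum_{k_0\in\bZ}\gamma\big(|k\cdot x-k_0|/\delta_k\big)
\]
minus its mean, up to $o(1)$ in $L^1(\bT^d)$.

Write $(k,k_0)=j(qk',p)$ with $j,q\ge1$, with $k'$ primitive and with $\gcd(p,q)=1$. The summand becomes $\gamma(j^nq^n|k'\cdot x-p/q|/\delta_{k'})$. The terms with given $j,q$ have total $L^1$-norm $O(j^{-n}q^{-d})$, both under the condition $jqk'\in\cK$ and under the condition $k'\in\cK$. For fixed $j,q$, exchanging the two conditions costs $o(1)$. The lemma follows by dominated convergence.
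\end{proof}

\subsection{Poisson approximation}
If $k,k'\in\bZ^d$ are linearly independent, then $k\cdot x$ and $k'\cdot x$ are independent and uniformly distributed on $\bT$. This is the only independence used in the next proof.

\begin{prop}\label{p:heat}
Let $\Gamma^\circ\in C_c^\infty((0,\infty)\times\bT)$ be a fixed real function, and let $\Gamma(z):=\Gamma^\circ(z,n(\rho z)^{1/n})$. Then
\begin{equation}\label{eq:heat}
\bE\,e^{i\cX(\Gamma)}=\exp\Big(\frac1{\zeta(n)}\int_0^\infty\cE(\Gamma(z))\,dz\Big)+o(1).
\end{equation}
\end{prop}

\begin{proof}
Restrict \eqref{eq:X} to $q\le J$, which costs $O(1/J)$ in $L^1(\bT^d)$. From now on constants may depend on $J$, and $k$ runs over $\cK^{\rm pr}$. Put $\Psi:=e^{i\Gamma}-1$ and
\[
\psi_k(\vartheta):=\sum_{p/q,\ q\le J}\Psi\big(q^n|\vartheta-p/q|/\delta_k\big).
\]
For large $T$ the summands have disjoint supports. So $|1+\psi_k|=1$, and the exponential of $i$ times the truncated sum \eqref{eq:X} is $\prod_k(1+\psi_k(k\cdot x))$. We shall prove that
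\begin{equation}\label{eq:indep}
\bE\prod_k\big(1+\psi_k(k\cdot x)\big)=\prod_k\Big(1+\int_\bT\psi_k\Big)+o(1).
\end{equation}
With $\varphi$ denoting Euler's function, $\int_\bT\psi_k=2\delta_k\sum_{q\le J}\varphi(q)q^{-n}\int_0^\infty\Psi$. Also $\max_k\delta_k\to0$ and $\sum_{q\ge1}\varphi(q)q^{-n}=\zeta(d)/\zeta(n)$. Hence \eqref{eq:heat} follows from \eqref{eq:indep} and \eqref{eq:mass} after centering and letting $J\to\infty$.

\emph{Step 1: interpolation.} For $\tau>0$, let $c_k$ be the result of applying the heat operator $e^{\tau\partial_1^2}$ to $1+\psi_k(k\cdot x)$, where $\partial_1=\partial/\partial x_1$. It is a function of $k\cdot x$, obtained by convolving $1+\psi_k$ with a Gaussian of width comparable to $k_1\sqrt\tau$. In particular, $|c_k|\le1$. The two products in \eqref{eq:indep} give the limits of $\bE\prod_kc_k$ as $\tau\to0$ and $\tau\to\infty$. Integration by parts gives
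\[
\frac d{d\tau}\,\bE\prod_kc_k=-\bE\sum_{k\ne k'}\partial_1c_k\,\partial_1c_{k'}\prod_{k''\ne k,k'}c_{k''}.
\]
Put $\tau=e^{-2s}$ and $d_k:=\sqrt\tau\,\partial_1c_k$. It suffices to show that
\begin{equation}\label{eq:Q}
\int_\bR\bE|\mathcal Q(s)|\,ds\to0,\qquad \mathcal Q(s):=\sum_{k\ne k'}d_kd_{k'}\prod_{k''\ne k,k'}c_{k''}.
\end{equation}

\emph{Step 2: bounds for one factor.} Let $s_k:=\ln(k_1/\delta_k)$. The width of the Gaussian is comparable to $\delta_k\varsigma$, where $\varsigma:=e^{s_k-s}$. The function $d_k$ is the convolution of $\psi_k$ with a kernel of this width, which has integral zero and bounded $L^1$-norm. As $\|\psi_k\|_1\ll\delta_k$, we have for all $s$
\begin{equation}\label{eq:one}
|c_k-1|\ll\delta_k+e^{s-s_k},\qquad \|d_k\|_\infty\ll e^{s-s_k},\qquad \|d_k\|_1\ll\delta_k .
\end{equation}
We claim that
\begin{equation}\label{eq:two}
\|d_k\|_1\ll\delta_k\big(e^{s_k-s}+e^{-|s-s_k-\ln R|}\big)\qquad\text{for }s\ge s_k .
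\end{equation}
Write $\Psi=\Psi_0+\Psi_1$, where $\Psi_0(z)$ is the mean of $e^{i\Gamma^\circ(z,\vartheta)}-1$ over $\vartheta$. Then $\|\Psi_0'\|_1\ll1$ and $\|\Psi_1'\|_1\ll R$. So these two parts contribute $O(\delta_k\varsigma)$ and $O(\delta_kR\varsigma)$ to $\|d_k\|_1$. Taking a periodic primitive in $\vartheta$, we can also write $\Psi_1=\Psi_2'+\Psi_3$ with $\|\Psi_2\|_1+\|\Psi_3\|_1\ll1/R$. Since $\varsigma\le1$, the contribution of $\Psi_1$ is therefore also $O(\delta_k/(R\varsigma))$. This proves \eqref{eq:two}.

The energy identity for the heat equation gives
\begin{equation}\label{eq:energy}
\sum_k\int_\bR\|d_k\|_2^2\,ds\le\frac14\sum_k\|\psi_k\|_2^2\ll1 .
\end{equation}
Moreover, $s_k=l_1(k)+\sm{l(k)}+\ln(MR^n)+O(1)$. Only $O(L^{d-1})$ points $l\in\cB$ have a given value of $l_1+\sm l$. Hence, uniformly in $s$,
\begin{equation}\label{eq:spread}
\sum_{k:\ |s_k-s|\le1}\delta_k\ll1/L .
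\end{equation}

\emph{Step 3: summation.} Fix a large $C$. Call $k$ \emph{active} at time $s$ if $s\ge s_k-C$, and \emph{inactive} otherwise. By \eqref{eq:one}, inactive $k$ satisfy $|c_k-1|\le1/2$. Put
\[
U:=\sum_{k\text{ active}}|d_k|,\qquad U':=\sum_{k\text{ inactive}}\frac{d_k}{c_k},\qquad \mathsf m(s):=\bE U .
\]
Splitting the pairs $k,k'$ into three types and using $|c_k|\le1$, we get
\[
|\mathcal Q|\le\sum_{k\ne k'\text{ active}}|d_kd_{k'}|+2U|U'|+|U'|^2+\sum_{k\text{ inactive}}|d_k/c_k|^2 .
\]
For inactive $k$, the function $d_k/c_k=\sqrt\tau\,\partial_1\log c_k$ has mean zero. The forms $k\cdot x$, $k\in\cK^{\rm pr}$, are pairwise independent. Therefore
\begin{gather*}
\|U'\|_2^2=\sum_{k\text{ inactive}}\|d_k/c_k\|_2^2,\qquad \|U\|_2^2\le\mathsf m^2+\sum_k\|d_k\|_2^2,\\
\bE|\mathcal Q|\le\mathsf m^2+2\|U\|_2\|U'\|_2+2\|U'\|_2^2 .
\end{gather*}
By \eqref{eq:one} and \eqref{eq:two}, $\int\mathsf m\,ds\ll C$. Together with \eqref{eq:spread}, these bounds also give $\sup\mathsf m\ll C/L$. Both estimates are uniform in $R$, and so $\int\mathsf m^2\,ds\to0$. Next, \eqref{eq:one} gives $\|d_k\|_2^2\ll\delta_ke^{s-s_k}$, whence $\int\|U'\|_2^2\,ds\ll e^{-C}$. Using \eqref{eq:energy} and the Cauchy--Schwarz inequality, we conclude that
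\[
\limsup_{T\to\infty}\int_\bR\bE|\mathcal Q(s)|\,ds\ll e^{-C/2}.
\]
As $C$ is arbitrary, this proves \eqref{eq:Q}.
\end{proof}

The left side of \eqref{eq:heat} and its main term are uniformly Lipschitz functions of $\Gamma\in L^1(0,\infty)$. Hence \eqref{eq:heat} extends to every family $\Gamma$ which, for each $\eps>0$, is eventually within $\eps$ in $L^1$ of a family of the form considered in Proposition~\ref{p:heat}.

\section{Completion of proof}\label{sec:end}

We work with an arbitrary $c\in(0,1)$. For $c=1/2$ we have $N_{0,b,T}=N_{b,T}$ almost everywhere. So the first sentence of Theorem~\ref{th:3} is proved together with Theorems~\ref{th:1} and~\ref{th:2}.

\begin{proof}[Proof of Theorem~\ref{th:3}\textup{(i), (ii)} and Theorem~\ref{th:2}\textup{(i)}]
If $b$ is bounded and $V\gg1$, then (A) holds and $V\sim\Delta M=B^2$. We apply Proposition~\ref{p:A}.

Suppose that $V\to\infty$. Keeping only $j\le J$ in the definition of $G_\theta$ gives a function bounded by $J$, at $L^2$-distance $O(J^{-1/2}(1-\theta)^{1/2})$ from $G_\theta$. Expanding $\cE$ to second order and letting $J\to\infty$, we see that the exponent in Proposition~\ref{p:A} is $-\frac12t^2\sigma(\theta)^2+o(1)$. This proves the central limit theorem.

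Conversely, suppose that $V$ is bounded along a subsequence. Then so is $\bE N=V+O(1)$. As $N$ is a non-negative integer, its distribution has an atom whose mass is bounded below. So no affine normalization of $N$ converges to a non-degenerate normal law.

If $V\to\lambda$, then Theorem~\ref{th:3}(ii) follows from Proposition~\ref{p:A} and the identity $\int G_\theta=(1-\theta)\zeta(n)$. The set $\{z>0:G_0(z)\ge j\}$ has measure $j^{-n}$, so the case $a=0$ is Theorem~\ref{th:2}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}\textup{(ii), (iii)}]
By Proposition~\ref{p:reduce} and Lemma~\ref{l:dual},
\[
\frac{N-V}{b\rho^{-1/\alpha}}=\cX(\Gamma_T)+\mathcal R'+o_P(1),
\]
where $\|\mathcal R'\|_2\ll K^{-1/2}$ with a constant independent of $K$.

Suppose first that $\rho\to\lambda<\infty$. By \eqref{eq:gstar} and \eqref{eq:major}, $\Gamma_T$ converges in $L^1$ to
\[
\Gamma^K(z):=\lambda^{1/\alpha}\int\tau_s\,\cV(\tau_s\lambda z)\,\kappa_1(s)\,ds,\qquad \tau_s=1+\frac{s}{K\max(1,\lambda)^{1/n}} .
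\]
So \eqref{eq:heat} applies to $t\Gamma_T$, and its exponent tends to $\zeta(n)^{-1}\int\cE(t\Gamma^K)$. As $K\to\infty$, we have $\Gamma^K(z)\to\lambda^{1/\alpha}\cV(\lambda z)$.

Now suppose that $\rho\to\infty$. For fixed $z$,
\[
n(\tau_s\rho z)^{1/n}=n(\rho z)^{1/n}+sz^{1/n}/K+o(1).
\]
By \eqref{eq:J}, \eqref{eq:gstar} and \eqref{eq:major}, the function $\Gamma_T(z)-\Gamma^K(z,n(\rho z)^{1/n})$ tends to zero in $L^1$, where now
\[
\Gamma^K(z,\vartheta):=\frac{z^{-1/\alpha}}{\pi\sqrt n}\sum_{j\ge1}\frac{\widehat\kappa_1(jz^{1/n}/K)}{j^{(n+1)/2}}\cos\Big(2\pi j\vartheta+\frac{(n-3)\pi}4\Big).
\]
This function is continuous, and its supremum over $\vartheta$ is integrable in $z$. It can thus be approximated by elements of $C_c^\infty((0,\infty)\times\bT)$ in the norm $\int\sup_\vartheta|\cdot|\,dz$. So \eqref{eq:heat} again applies to $t\Gamma_T$. By the Riemann--Lebesgue lemma, its exponent tends to $\zeta(n)^{-1}\iint\cE(t\Gamma^K)\,d\vartheta\,dz$. As $K\to\infty$, we have $\Gamma^K(z,\vartheta)\to z^{-1/\alpha}\Xi(\vartheta)$.

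In both cases $|\Gamma^K|\ll z^{-1/\alpha}$ uniformly in $K$. Since $|\cE(s)|\ll\min(|s|,s^2)$ and $1<\alpha<2$, we may let $K\to\infty$ in the exponent by dominated convergence. This gives (iii), and it gives (ii) after rescaling. Replacing $t$ by $rt$, $r>0$, multiplies the exponent in (iii) by $r^\alpha$, so that law is $\alpha$-stable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:1}]
Assume \eqref{eq:range}. Then $L\sim\ln T$, $V\sim bM\to\infty$ and $\rho\to0$. Every sequence $T\to\infty$ has a subsequence on which $b$ is bounded or tends to infinity. Theorem~\ref{th:3}(i) and Proposition~\ref{p:B} give the same normal limit in the two cases.

If \eqref{eq:range} fails, then one of the following holds along a subsequence.
\begin{itemize}
\item The quantity $b(\ln T)^d$ is bounded. Then $V\ll b\ln^d(T/b)$ is bounded, and we have already excluded a normal limit.
\item We have $T/b\to\infty$ and $\rho\to\lambda\in(0,\infty)$. Then $V^{1/2}\sim\lambda^{-1/2}b$, and Theorem~\ref{th:2}(ii) applies. By \eqref{eq:J}, the function $\cV$ is not identically zero. So the limit has a non-zero L\'evy measure and is not normal.
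\item We have $T/b\to\infty$ and $\rho\to\infty$. Then $B=o(V^{1/2})$, and $(N-V)/V^{1/2}\to0$ in measure by Theorem~\ref{th:2}(iii).
\item The ratio $T/b$ is bounded. Since $N$ and $V$ do not depend on $b$ for $b\ge T$, we may assume that $b\le T$. Then $V\asymp T$ and $\sum_{m\in\bN_0^d}\eps_m^{1/2}\ll1$. Lemma~\ref{l:boundary} with $r=T^{1/n}$ gives $\bE|\Pi N|\ll T^{d/(2n)}$. Together with Lemma~\ref{l:axes}(ii) and $\bE N=V+O(1)$, this shows that $(N-V)/V^{1/2}\to0$ in measure.
\end{itemize}
In none of these cases is the limit a non-degenerate normal law.
\end{proof}

\end{document}
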